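\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bs}{\backslash}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
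\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Cusp}{\operatorname{Cusp}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Borcherds lifts of higher genus]{On Borcherds lifts of higher genus and the complement of the special divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Borcherds lift of genus $r$ with values in logarithmic $r$-forms on orthogonal modular varieties of dimension $n>4r$, and we prove a converse theorem for it for all congruence subgroups. We show that these forms represent the entire cohomology of the complement of the special divisors in degrees below $n/4$. As an application we obtain a Gersten type resolution which describes all higher relations among special cycles in this range. The main tool is a vanishing theorem for the higher syzygies of formal Fourier--Jacobi series.
\end{abstract}

\maketitle

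\section{Introduction}

The multiplicative lift of Borcherds \cite{Bo1} produces modular forms on $\Orth(n,2)$ whose divisors are combinations of special divisors. The converse theorem asserts that there are no other such forms. Bruinier proved it for lattices that split two hyperbolic planes \cite{Br1}, and later under weaker hypotheses \cite{Br2}; see also \cite{BF} and \cite{LZZ}. In topological terms, it says that logarithmic derivatives of Borcherds products span the first cohomology of the complement of the special divisors.

Here we determine the cohomology of this complement in all degrees below $n/4$. The answer is given by a Borcherds lift of higher genus.

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$ with $n\geq 5$. Fix a component $\hat\D$ of
\[
\{z\in V(\C):\; (z,z)=0,\ (z,\bar z)<0\},
\]
put $\D=\hat\D/\C^\times$, and let $\SO(V)(\Q)^+$ be the stabilizer of $\D$ in $\SO(V)(\Q)$. For a neat congruence subgroup $\Gamma$ of this group we have the modular variety $X_\Gamma=\Gamma\bs\D$ and the $\C^\times$-bundle $\hat X_\Gamma=\Gamma\bs\hat\D$ over it. Modular forms of integral weight are functions on $\hat X_\Gamma$. A positive definite subspace $E\subset V$ of dimension $c$ defines a \emph{special subvariety} of codimension $c$, the image of $\{z:\, z\perp E\}$. We put
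\[
H^d(U_\Gamma)=\varinjlim_Z H^d(X_\Gamma\setminus Z,\C),
\]
where $Z$ runs through the finite unions of special divisors. This space has a weight filtration $W$ with weights between $d$ and $2d$. Let $\Omega^d_{\log}(X_\Gamma)$ be the space of $d$-forms that are regular on some $X_\Gamma\setminus Z$ and have logarithmic poles on a normal crossings compactification of it. By \cite{De} it is the step $F^d$ of the Hodge filtration of $H^d(U_\Gamma)$. We define $H^d(\hat U_\Gamma)$ and $\Omega^d_{\log}(\hat X_\Gamma)$ in the same way.

\begin{theorem}\label{thm:pure}
Let $w<n/2$. Then $\Gr^W_wH^d(U_\Gamma)=0$ unless $w=2d$. In particular, for $d<n/4$ the space $H^d(U_\Gamma)$ is pure of type $(d,d)$, and
\[
\Omega^d_{\log}(X_\Gamma)\cong H^d(U_\Gamma).
\]
The same holds for $\hat U_\Gamma$ and $\hat X_\Gamma$.
\end{theorem}

For hyperplane arrangements the corresponding statement goes back to Arnold and Brieskorn \cite{Bri}. The bound on $w$ is a natural one: from degree $n/2$ on, $X_\Gamma$ can carry holomorphic forms, and these violate the conclusion.

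We now describe the logarithmic forms. By the Koecher principle, a weakly holomorphic Siegel modular form of genus $r>1$ is holomorphic, so it cannot serve as input for a lift. We generalize instead the description of a weakly holomorphic form as a principal part which annihilates all cusp forms \cite{Bo2}.

Let $k=1+n/2$. An element of $C^i$ assigns to every $i$-tuple of pairwise orthogonal lines in the symplectic space $\Q^{2r}$ a cuspidal formal Fourier--Jacobi series of weight $k$ along the span of the lines. It is required to be alternating, and equivariant for some congruence subgroup. Fourier expansion defines a complex
\begin{equation}\label{eq:C}
0\longrightarrow C^0\longrightarrow C^1\longrightarrow C^2\longrightarrow\cdots,
\end{equation}
in which $C^0$ is the space of Siegel cusp forms of genus $r$. Finite linear combinations of Fourier coefficients form a predual complex $P_\bullet$ of \emph{principal parts}, and we put $M^!_r=H_r(P_\bullet)$; see Section~\ref{sect:fj}. This is a smooth representation of $G_f=\Mp_{2r}(\A_f)$ which depends only on $r$ and $k$. For $r=1$ it is the space of weakly holomorphic modular forms of weight $1-n/2$.

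\begin{theorem}\label{thm:lift}
Assume that $n>4r$, and let $\omega$ be the Weil representation of $G_f$ on the Schwartz space $\calS(V(\A_f)^r)$. There is an $\SO(V)(\Q)^+$-equivariant isomorphism
\[
\Phi_r:(\omega\otimes M^!_r)_{G_f}\longrightarrow \varinjlim_\Gamma\Omega^r_{\log}(\hat X_\Gamma).
\]
\end{theorem}

The residues of a lift are read off from its principal part, see Remark~\ref{rem:explicit}. Up to a constant factor, $\Phi_1$ takes a vector valued weakly holomorphic form to the logarithmic derivative of its Borcherds product. The surjectivity of $\Phi_r$ is thus a converse theorem in genus $r$. It requires no splitting hypothesis on a lattice.

\begin{theorem}\label{thm:gersten}
Assume that $n>4r$. Let $X^{(c)}$ be the set of special subvarieties of $X_\Gamma$ of codimension $c$, each replaced by its normalization. The residue maps and the cycle class map form an exact sequence
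\[
0\to\Omega^r_{\log}(X_\Gamma)\to\bigoplus_{Y\in X^{(1)}}\Omega^{r-1}_{\log}(Y)\to\cdots\to\bigoplus_{Y\in X^{(r-1)}}\Omega^1_{\log}(Y)\to\bigoplus_{Y\in X^{(r)}}\C\to H^{2r}(X_\Gamma,\C)\to0.
\]
\end{theorem}

Exactness at the right end is the theorem of Bergeron, Li, Millson and Moeglin \cite{BLMM}, which we use. The preceding step concerns relations among special cycles. It is closely tied to Kudla's modularity conjecture, proved by Zhang \cite{Zh} and by Bruinier and Raum \cite{BR1}. The remaining steps determine the relations among the relations, to all orders. The closest construction known to us is due to Ma \cite{Ma}, who builds from Borcherds products a complex that maps to the Gersten complex of $X_\Gamma$.

All three theorems rest on the following result, in which $k\in\frac12\Z$ is arbitrary.

\begin{theorem}\label{thm:fjintro}
If $k>2r$, then the complex \eqref{eq:C} is exact in all degrees $i<r$.
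\end{theorem}

Exactness in degree $1$ is the convergence of symmetric formal Fourier--Jacobi series, see \cite{BR1}, \cite{BR2}, \cite{Po}. Cohomological interpretations of that statement are given in \cite{BR2}, \cite{Fl} and \cite{Fa}.

To treat the higher degrees, we contract the Tits building of $\Sp_{2r}(\Q)$ separately for each point $\tau$ of the Siegel upper half space. The contraction only introduces vectors which, in the metric of $\tau$, are much shorter than a given bound. This is in the spirit of the reduction of modular symbols in \cite{AR} and \cite{Gu}. After applying the Bergman projection, it gives an approximate contracting homotopy of a finite dimensional truncation of \eqref{eq:C}, and this suffices for exactness. We then identify $(\omega\otimes P_\bullet)_{G_f}$ with a row of the weight spectral sequence of $\hat U_\Gamma$. Besides \cite{BLMM}, which relies on Arthur's classification, this uses the doubling method as in \cite{Li2} and \cite{BF}, and local results of Chen and Zou \cite{CZ}.

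One part of Brieskorn's theorem has no counterpart here. We do not prove that the lifts of genus $r$ are spanned by wedge products of lifts of genus $1$.

Section~\ref{sect:prelim} fixes notation and lists the results that we quote. The contraction of the building is constructed in Section~\ref{sect:short}, and Theorem~\ref{thm:fjintro} is proved in Section~\ref{sect:fj}. Section~\ref{sect:cycles} relates special cycles to principal parts. Theorems~\ref{thm:pure} and~\ref{thm:lift} are proved in Section~\ref{sect:main}, and Theorem~\ref{thm:gersten} in Section~\ref{sect:appl}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Siegel and Jacobi forms}
Let $\Lambda=\Z^{2r}$ with its standard symplectic form $\langle\cdot,\cdot\rangle$, and let $I_0\subset\Q^{2r}$ be the Lagrangian spanned by $e_1,\dots,e_r$. Orthogonality in $\Q^{2r}$ refers to $\langle\cdot,\cdot\rangle$. A point $\tau$ of the Siegel upper half space $\H_r$ defines a Euclidean norm $|\cdot|_\tau$ on $\R^{2r}$, equivariantly for $\Sp_{2r}(\R)$. With $Y=\Im(\tau)$ we have
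\[
|\langle v,w\rangle|\leq|v|_\tau|w|_\tau,\qquad |e_1|_\tau^2=(Y^{-1})_{11}.
\]

Let $G=\Mp_{2r}(\R)$, and let $G_\Q$ be the inverse image of $\Sp_{2r}(\Q)$. It embeds densely into $G_f$. Congruence subgroups of $G_\Q$ are its intersections with compact open subgroups of $G_f$. A $G_\Q$-module in which every vector is fixed by a congruence subgroup is the same as a smooth $G_f$-module. The group $G$ acts on functions on $\H_r$ in weight $k$. This action is compatible with
\[
|F|_k(\tau)=\det(Y)^{k/2}|F(\tau)|,\qquad \|F\|=\sup_\tau|F|_k(\tau).
\]
We call $F$ \emph{bounded} if $\|F\|<\infty$. We write $\Cusp_{r,k}$ for the space of cusp forms of genus $r$ and weight $k$ for all congruence subgroups. It is an admissible unitary $G_f$-module. We put $\Cusp_{0,k}=\C$ and $e(t)=e^{2\pi it}$.

Let $I\subset\Q^{2r}$ be isotropic of dimension $a$, and put $j=r-a$. The pointwise stabilizer $G_I$ of $I$ is the semidirect product of $\Mp_{2j}$ and a Heisenberg group with center $\operatorname{Sym}^2I$. Characters of this center correspond to quadratic forms $S$ on $I$. For a congruence subgroup $\Gamma'$, let $J_{I,S}(\Gamma')$ be the space of bounded holomorphic functions on $\H_r$ which are invariant under $\Gamma'\cap G_I$ and transform under $\operatorname{Sym}^2I(\R)$ with the character given by $S$. These are the Jacobi cusp forms of index $S$. The space is finite dimensional, and it vanishes unless $S$ is positive definite. For the union $J_{I,S}$ over all $\Gamma'$, the theta decomposition gives
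\begin{equation}\label{eq:thetadec}
J_{I,S}\cong\omega_S\otimes\Cusp_{j,k-a/2}
\end{equation}
as modules for the finite adelic group $G_{I,f}$. Here $\omega_S$ is the Schr\"odinger--Weil representation on $\calS(I(\A_f)^j)$.

We view $x\in V^r$ as a linear map $I_0\to V$, so that $Q(x)$ is a quadratic form on $I_0$. The Weil representation $\omega=\omega_{V,r}$ is normalized so that forming theta series is $G_\Q$-equivariant.

\subsection{Cohomology in low degree}
Let $\lambda\in H^2(X_\Gamma)$ be the class of the line bundle of modular forms of weight $1$. In degrees below $n-1$, the cohomology of $X_\Gamma$ agrees with its $L^2$-cohomology and therefore satisfies the hard Lefschetz theorem. For $s<n/2$, the group $H^s(X_\Gamma)$ vanishes if $s$ is odd, and is spanned by classes of special subvarieties if $s$ is even. For these facts we refer to \cite{BLMM}. The Gysin sequence now gives, for $s<n/2$,
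\begin{equation}\label{eq:cone}
H^s(\hat X_\Gamma)=\begin{cases}0,&\text{if $s$ is odd,}\\ H^s(X_\Gamma)/\lambda H^{s-2}(X_\Gamma),&\text{if $s$ is even.}\end{cases}
\end{equation}
In particular, this group is pure of weight $s$.

\subsection{Local theta lifts}
Let $p$ be a prime, let $V_p=V\otimes\Q_p$, and let $\omega_p$ be the Weil representation on $\calS(V_p^j)$. We assume that $\dim V\geq 4j+3$. Then $V_p$ has Witt index at least $2j$, so we are in the stable range. The commutator subgroup $\Orth(V_p)'$ is the common kernel of the determinant and the spinor norm.

\begin{lemma}\label{lem:chi}
If $\chi$ is a non-trivial character of $\Orth(V_p)$, then $\Hom_{\Orth(V_p)}(\calS(V_p^{2j}),\chi)=0$.
\end{lemma}

\begin{proof}
Any $2j$ vectors lie in a non-degenerate subspace of dimension at most $4j$. So their stabilizer contains the orthogonal group of a non-degenerate space of dimension at least $3$, and $\chi$ takes the value $-1$ on it. Hence no orbit carries a $\chi$-equivariant distribution. The claim follows from \cite[Theorem 6.9]{BZ}.
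\end{proof}

\begin{proposition}\label{prop:local}
Let $\pi$ run through the irreducible unitary representations of $\Mp_{2j}(\Q_p)$ for which $\omega_p\otimes\pi^\vee$ factors through $\Sp_{2j}(\Q_p)$.
\begin{enumerate}
\item[(i)] The smooth homology $H_t(\Sp_{2j}(\Q_p),\omega_p\otimes\pi^\vee)$ vanishes for $t>0$.
\item[(ii)] The spaces $\Theta(\pi)=H_0(\Sp_{2j}(\Q_p),\omega_p\otimes\pi^\vee)$ are irreducible and pairwise non-isomorphic as representations of $\Orth(V_p)'$.
\end{enumerate}
\end{proposition}

\begin{proof}
For unitary $\pi$ in the stable range, Chen and Zou prove that $\Ext^t(\omega_p,\pi)$ has no non-zero $\Orth(V_p)$-smooth vectors for $t>0$, and that $\Theta(\pi)$ is irreducible under $\Orth(V_p)$, see \cite[Proposition 5.1 and Section 7]{CZ}. The first statement is dual to (i). By Howe duality \cite{GT}, the $\Theta(\pi)$ are pairwise non-isomorphic under $\Orth(V_p)$.

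For (ii) it remains to exclude $\Theta(\pi')\cong\Theta(\pi)\otimes\chi$ with $\chi\neq1$. Irreducible representations of $\Orth(V_p)$ are self-dual \cite{MVW}. So such an isomorphism would make $\chi$ a quotient of $\calS(V_p^j)\otimes\calS(V_p^j)$, contrary to Lemma~\ref{lem:chi}.
\end{proof}

\section{Short isotropic vectors}\label{sect:short}

The \emph{length} at $\tau$ of a line $\ell\subset\Q^{2r}$ is $|v|_\tau$, where $v$ generates $\ell\cap\Lambda$. The line is \emph{$R$-short} if its length is at most $R$. Let $\Delta_i$ be the real vector space spanned by the alternating symbols $\sigma=\ell_1\wedge\dots\wedge\ell_i$ of pairwise orthogonal lines, with $\Delta_0=\R$ and the usual boundary operator $\partial$. For $J\subset\{1,\dots,i\}$ we write $\sigma_J$ for the corresponding face. A chain is $R$-short if all its lines are. Its \emph{mass} is the sum of the absolute values of its coefficients.

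The simplicial complex of sets of pairwise orthogonal lines is homotopy equivalent to the Tits building of $\Sp_{2r}(\Q)$, because the lines in a non-zero isotropic subspace form a contractible subcomplex. By the Solomon--Tits theorem \cite{AB}, the complex $\Delta_\bullet$ is therefore exact in degrees $i<r$. We need a quantitative version of this. We call a function $M(R)$ \emph{slow} if $M(R)=O_\varepsilon(R^\varepsilon)$ for every $\varepsilon>0$.

\begin{proposition}\label{prop:short}
There are $\eta>0$ and a slow function $M$, depending only on $r$, such that the following holds for all sufficiently large $R$, uniformly in $\tau\in\H_r$.
\begin{enumerate}
\item[(i)] Every $R$-short cycle of degree $i<r$ and mass $1$ bounds an $R$-short chain of mass at most $M(R)$.
\item[(ii)] On the $R$-short chains of degree $i<r$ there is a linear operator $h_\tau$ with $\partial h_\tau+h_\tau\partial=1$ of the form
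\[
h_\tau\sigma=\sum_{J\subset\{1,\dots,i\}}\sigma_J\wedge c_J(\sigma,\tau).
\]
Here $c_J(\sigma,\tau)$ is an $R^{1-\eta}$-short chain of degree $i+1-|J|$ and mass at most $M(R)$, whose lines lie in $\sigma_J^\perp$. It is $\Sp_{2r}(\Z)$-equivariant and measurable in $\tau$, and it depends on $\tau$ only through the restriction of $|\cdot|_\tau$ to $\sigma_J^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $r$. For $0\leq b\leq r$ put $\eta_b=\frac12(2r)^{-b}$ and $R_b=R^{1-\eta_b}$, and let $\eta=\eta_r$.

1. Let $I$ be an isotropic subspace of dimension $a\geq1$ which is spanned by $R$-short lines, and let $1\leq b\leq r-a$. \emph{We claim that every $R_{b-1}$-short cycle $z$ of degree $b-1$ in $I^\perp$ bounds an $R_b$-short chain in $I^\perp$, the mass growing by at most a slow factor.}

If $I$ contains an $R_{b-1}$-short line $\ell$, then $z=\partial(\ell\wedge z)$. Otherwise no line of $z$ lies in $I$, and we may project $z$ to a cycle $\bar z$ in $I^\perp/I$. The image of $\Lambda\cap I^\perp$ is a unimodular symplectic lattice, and the quotient norm comes from a point of $\H_{r-a}$. By (i) in genus $r-a$, we have $\bar z=\partial\bar y$ for an $R_{b-1}$-short chain $\bar y$.

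We lift the lines of $\bar y$. Let $v_1,\dots,v_a\in\Lambda$ be a basis of $I$ with $|v_l|_\tau\leq R$. Let $w\in\Lambda\cap I^\perp$ have a non-zero image of norm at most $R_{b-1}$. Write $w=w'+\sum t_lv_l$ with $t_l\in\R$ and $|w'|_\tau\leq R_{b-1}$. Put $x=R/R_{b-1}$ and $D=\lceil x^{1/r}\rceil$. By Dirichlet's approximation theorem there are integers $1\leq q\leq D^a$ and $n_l$ with $|qt_l-n_l|\leq1/D$. Since $a\leq r-1$, we obtain
\[
\Big|qw-\sum n_lv_l\Big|_\tau\leq D^aR/x+aR/D=O(Rx^{-1/r}).
\]
For large $R$ this is at most $Rx^{-1/(2r)}=R_b$. So every $R_{b-1}$-short line of $I^\perp/I$ has an $R_b$-short lift. We fix such lifts and apply them to $\bar y$ and $\bar z$, obtaining $y'$ and $z'=\partial y'$.

The cycle $z'$ arises from $z$ by replacing each line $\ell$ by a line $\ell'\subset\ell+I$. If $\ell_1,\dots,\ell_{b-1}$ are pairwise orthogonal, then so are all the $\ell_l$ and $\ell'_l$ together. Hence the usual prism operator writes $z-z'$ as the boundary of an $R_b$-short chain of mass at most $r$ times that of $z$. This proves the claim.

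2. Let $\mathbf T\subset\Delta\otimes\Delta$ be the subcomplex spanned by those $\alpha\otimes\beta$ for which $\alpha$ is $R$-short and all lines of $\beta$ lie in $\alpha^\perp$. Put $\mathbf T'=\mathbf T/(1\otimes\Delta)$. For $R$-short $\sigma$ of degree $i<r$ we construct
\[
H\sigma=\sum_{J\neq\emptyset}\sigma_J\otimes c_J(\sigma)\quad\text{with}\quad\partial H\sigma+H\partial\sigma=\sigma\otimes1\quad\text{in $\mathbf T'$,}
\]
where $c_J(\sigma)$ has degree $b=i+1-|J|$, is $R_b$-short, and has slow mass.

We proceed by induction on $i$ and, for given $\sigma$, by descending induction on $|J|$. The element $\sigma\otimes1-H\partial\sigma$ is a cycle. Subtract from it the boundaries of the terms $\sigma_{J'}\otimes c_{J'}(\sigma)$ with $|J'|>|J|$. The result is a cycle without components at faces larger than $\sigma_J$. So its component at $\sigma_J$ is $\sigma_J\otimes z_J$ for a cycle $z_J$ in $\sigma_J^\perp$. If $\sigma_J=\sigma$, then $z_J=1$. Otherwise
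\begin{equation}\label{eq:zJ}
z_J=\sum_{l\notin J}\big(\pm c_J(\sigma\setminus\ell_l)\pm c_{J\cup\{l\}}(\sigma)\big).
\end{equation}
In both cases $z_J$ has degree $b-1$, is $R_{b-1}$-short, and has slow mass. The span of $\sigma_J$ has dimension $a\leq|J|$, so that $b\leq r-a$. Step 1 provides $c_J(\sigma)$ with $(-1)^{|J|}\partial c_J(\sigma)=z_J$, as required.

3. We prove (i). The map $\alpha\otimes\beta\mapsto\alpha\wedge\beta$ commutes with $\partial$. In $\mathbf T$, the difference $\sigma\otimes1-\partial H\sigma-H\partial\sigma$ is a signed sum of the terms $1\otimes c_{\{l\}}(\sigma)$ if $i>0$, and equals $1\otimes 1$ if $i=0$. Consequently every $R$-short cycle is homologous, through an $R$-short chain, to an $R^{1-\eta}$-short cycle, and the masses grow by a slow factor. We repeat this until the cycle is $L$-short for a constant $L$. This takes $O(\log\log R)$ steps. For every $\varepsilon>0$ the accumulated factor is at most $C_\varepsilon^{O(\log\log R)}R^{\varepsilon/\eta}$, so it is slow.

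It remains to fill an $L$-short cycle $z$ with bounded lengths and bounded loss of mass. If some line $\ell$ has length less than $1/L$, then it is orthogonal to all $L$-short lines, because $\langle\cdot,\cdot\rangle$ is integral on $\Lambda$. In that case $z=\partial(\ell\wedge z)$. Otherwise, by Mahler's criterion, an element of $\Sp_{2r}(\Z)$ moves $\tau$ into a fixed compact set. Then $z$ lies in a fixed finite dimensional space, and the exactness of $\Delta_\bullet$ gives the assertion.

4. By (i), the claim of Step 1 also holds for $I=0$. So Step 2 can be carried out in $\mathbf T$, including $J=\emptyset$. This gives $h_\tau$.

Finally we make the choices canonical. Fix the slow mass bounds for each pair $(i,|J|)$ in advance. The admissible chains $c_J(\sigma)$ then form a non-empty compact convex subset of a finite dimensional space. We choose its unique element of least $\ell^2$-norm. This choice is alternating in $\sigma$ and equivariant. By \eqref{eq:zJ} and induction, it depends on $\tau$ only through the finite sets of $R_b$-short lines in $\sigma_J^\perp$ for $0\le b\le r$. This proves (ii).
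\end{proof}

\section{Syzygies of formal Fourier--Jacobi series}\label{sect:fj}

Let $\Gamma'$ be a normal congruence subgroup of $\Mp_{2r}(\Z)$.

\begin{definition}
Let $C^i(\Gamma')$ be the space of alternating $\Gamma'$-equivariant families $f=(f_{\sigma,S})$ with $f_{\sigma,S}\in J_{I,S}(\Gamma')$. Here $\sigma=(\ell_1,\dots,\ell_i)$ runs through the tuples of pairwise orthogonal lines, $I$ is the span of $\sigma$, and $S$ is a positive definite form on $I$. We let $(\delta f)_{\sigma,S}$ be the Fourier component of index $S$ of
\[
\sum_l(-1)^{l-1}f_{\sigma\setminus\ell_l,S_l},
\]
where $S_l$ is the restriction of $S$ to the span of $\sigma\setminus\ell_l$.
\end{definition}

For a primitive $v\in\Lambda$, let $u_v(t)$ be the one-parameter subgroup of $G$ which lifts the transvections along $v$. For $v=e_1$ it acts by $\tau_{11}\mapsto\tau_{11}+t$. These groups commute for orthogonal vectors, and they are all conjugate under $\Mp_{2r}(\Z)$. We fix $N$ such that $u_v(N)\in\Gamma'$ for all $v$.

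For a positive integer $m$, let $C^\bullet_m$ be the quotient complex of $C^\bullet(\Gamma')$ in which only the pairs $(\sigma,S)$ with $S(v_l)\leq m$ for all $l$ are retained. Here $v_l$ generates $\ell_l\cap\Lambda$. Each $C^i_m$ is finite dimensional. Indeed, $S$ takes values in $\frac1N\Z$ on $I\cap\Lambda$ if $J_{I,S}(\Gamma')\neq0$. By Hadamard's inequality, any basis of $I$ chosen among the $v_l$ then generates a sublattice of bounded index. So only finitely many orbits of pairs occur.

\begin{theorem}\label{thm:fj}
If $k>2r$ and $m$ is sufficiently large, then $C^\bullet_m$ is exact in all degrees $i<r$.
\end{theorem}

\subsection{Two estimates}
Since $k>2r$, the Bergman kernel of weight $k$ is integrable, see \cite[Section 6]{Kl}. It defines a $G$-equivariant projection $B$ from bounded measurable functions onto bounded holomorphic functions. More precisely, for every $\tau_0$ there is a holomorphic function $K$ such that
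\[
\det(Y_0)^{k/2}BF(\tau_0)=\int_{\H_r}F\bar K\det(Y)^k\,d\mu,\qquad\int_{\H_r}|K|_k\,d\mu=O(1),
\]
where $d\mu$ is the invariant measure. Implied constants in this section depend only on $r$, $k$ and $N$.

Let $\ell=\Q v$ with $v$ primitive. For a function $F$ invariant under $u_v(N)$ we put
\[
\Pi_\ell F=\frac1N\int_0^N\Big(\sum_{\substack{\nu\in N^{-1}\Z\\0<\nu\leq m}}e(-\nu t)\Big)\,F|_ku_v(t)\,dt.
\]
This is the projection onto the frequencies in $(0,m]$. It has norm $O(\log m)$ and commutes with $B$. For a tuple $\sigma$ of pairwise orthogonal lines we write $\Pi_\sigma$ for the product of the commuting operators $\Pi_\ell$ with $\ell\in\sigma$.

\begin{lemma}\label{lem:est}
Let $F$ be bounded, measurable and invariant under $u_v(N)$.
\begin{enumerate}
\item[(i)] If $F$ is holomorphic, then
\[
|F-\Pi_\ell F|_k(\tau)\ll(1+|v|_\tau^2)\exp(-\pi m/|v|_\tau^2)\,\|F\|.
\]
\item[(ii)] If $R^2\geq m$ and $F$ is supported where $|v|_\tau>R$, then
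\[
\|\Pi_\ell BF\|\ll(\log m)(m/R^2)^{k/2-r}\|F\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $v=e_1$. We vary $\tau_{11}$ and fix the other entries of $\tau$. Then $y=|v|_\tau^{-2}$ differs from $\Im(\tau_{11})$ by a constant and ranges over $(0,\infty)$, and $\det(Y)$ is proportional to $y$.

(i) The Fourier component $F_\nu$ satisfies $\|F_\nu\|\leq\|F\|$, and $|F_\nu|_k$ is proportional to $y^{k/2}e^{-2\pi\nu y}$. Hence $F_\nu=0$ for $\nu\leq0$. Comparing the values at $y$ and $y/2$, we get $|F_\nu|_k\leq2^{k/2}e^{-\pi\nu y}\|F\|$. Now sum over $\nu>m$.

(ii) Fix $\tau_0$ and $K$ as above. Let $K'$ be obtained by summing the translates of $K$ under $u_v(N\Z)$ and applying $\Pi_\ell$. On $\mathcal C=u_v(N\Z)\bs\H_r$ we have
\[
\det(Y_0)^{k/2}\,\Pi_\ell BF(\tau_0)=\int_{\mathcal C}F\bar K'\det(Y)^k\,d\mu,\qquad\int_{\mathcal C}|K'|_k\,d\mu=O(\log m).
\]
Let $A(y)$ be the integral of $|K'|$ over a period of $\Re(\tau_{11})$. The function $e(-m\tau_{11})K'$ is a polynomial in $e(-\tau_{11}/N)$, so its $L^1$-means increase with $y$. It follows that $A(y)\leq e^{2\pi}A(y')$ for $y\leq y'\leq1/m$. The measure $|K'|_k\,d\mu$ contributes $A(y)y^{k/2-r-1}dy$, and the substitution $y=my'/R^2$ gives
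\[
\int_0^{1/R^2}A(y)y^{k/2-r-1}\,dy\leq e^{2\pi}(m/R^2)^{k/2-r}\int_0^{1/m}A(y)y^{k/2-r-1}\,dy.
\]
Integration over the other entries of $\tau$ proves the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fj}}
We identify $f\in C^i_m$ with the family of finite sums $f_\sigma=\sum_Sf_{\sigma,S}$. Then $C^i_m$ is the space of alternating $\Gamma'$-equivariant families of bounded holomorphic functions with $\Pi_\sigma f_\sigma=f_\sigma$. We put $\|f\|=\max_\sigma\|f_\sigma\|$ and extend $\sigma\mapsto f_\sigma$ linearly to chains. In these terms
\[
(\delta f)_\rho=\Pi_\rho f_{\partial\rho}.
\]

Let $i<r$ and let $f\in C^i_m$ be a cocycle. We shall find $g\in C^{i-1}_m$ with
\begin{equation}\label{eq:half}
\|f-\delta g\|\leq\tfrac12\|f\|.
\end{equation}
This suffices: $f-\delta g$ is again a cocycle, so iteration shows that $f$ is a limit of coboundaries, and $C^i_m$ is finite dimensional.

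We apply Proposition~\ref{prop:short} with $R=m^{(1+\eta)/2}$. Let $\chi_\sigma$ be the characteristic function of the set of those $\tau$ at which $\sigma$ is $R$-short. For a tuple $\sigma'$ of degree $i-1$ we put
\[
\tilde g_{\sigma'}(\tau)=\chi_{\sigma'}(\tau)\,f_{h_\tau\sigma'}(\tau),\qquad g_{\sigma'}=\Pi_{\sigma'}B\tilde g_{\sigma'}.
\]
For $i=0$ we put $g=\tilde g=0$. The family $\tilde g$ is alternating, equivariant and bounded by $M(R)\|f\|$. Hence $g\in C^{i-1}_m$, and
\begin{equation}\label{eq:diff}
(f-\delta g)_\sigma=\Pi_\sigma B(f_\sigma-\tilde g_{\partial\sigma}).
\end{equation}
The identity $\partial h_\tau+h_\tau\partial=1$ gives $f_\sigma-\tilde g_{\partial\sigma}=F'+\sum_JF_J$, where
\[
F'=(1-\chi_\sigma)(f_\sigma-\tilde g_{\partial\sigma}),\qquad F_J(\tau)=\chi_\sigma(\tau)\,f_{\partial(\sigma_J\wedge c_J(\sigma,\tau))}(\tau).
\]
All these functions are invariant under $u_{v_l}(N)$ for $l=1,\dots,i$.

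We split $F'$ according to the first index $l$ with $|v_l|_\tau>R$. Each piece keeps this invariance, because the $v_l$ are pairwise orthogonal. Lemma~\ref{lem:est}(ii) gives
\begin{equation}\label{eq:err1}
\|\Pi_\sigma BF'\|\ll(\log m)^rM(R)\,m^{-\eta(k/2-r)}\|f\|.
\end{equation}

To estimate $F_J$, write $c_J(\sigma,\tau)=\sum_\kappa c_\kappa(\tau)\kappa$. For $l\in J$, the transvections along $v_l$ fix $\sigma_J^\perp$ pointwise. So $\chi_\sigma$ and all $c_\kappa$ are invariant under the real group $u_{v_l}(\R)$, and therefore
\[
\Pi_{\sigma_J}F_J=\chi_\sigma\sum_\kappa c_\kappa F_\kappa,\qquad F_\kappa=\Pi_{\sigma_J}f_{\partial(\sigma_J\wedge\kappa)}.
\]
The function $F_\kappa$ is holomorphic, and $\Pi_\kappa F_\kappa=0$ because $\delta f=0$. If $\kappa=\kappa_1\wedge\dots\wedge\kappa_b$, where $b\geq1$, this means that
\[
F_\kappa=\sum_{l=1}^b(1-\Pi_{\kappa_l})\Pi_{\kappa_1}\cdots\Pi_{\kappa_{l-1}}F_\kappa.
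\]
At a point with $c_\kappa(\tau)\neq0$, each $\kappa_l$ has squared length at most $R^{2(1-\eta)}=m^{1-\eta^2}$. By Lemma~\ref{lem:est}(i) we obtain
\begin{equation}\label{eq:err2}
\|\Pi_\sigma BF_J\|\ll(\log m)^{2r}M(R)\,m\exp(-\pi m^{\eta^2})\|f\|.
\end{equation}
Since $M$ is slow, the factors in front of $\|f\|$ in \eqref{eq:err1} and \eqref{eq:err2} tend to $0$ as $m\to\infty$. With \eqref{eq:diff} this proves \eqref{eq:half}. \qed

\subsection{Principal parts}
Put $P_i(\Gamma')=\varinjlim_m(C^i_m)^*$. This is the space of finite linear combinations of Fourier coefficient functionals on $C^i(\Gamma')$, and its dual is $C^i(\Gamma')$. Let $C^i$ and $P_i$ be the direct limits over $\Gamma'$, the latter formed with the transposes of the averaging maps. They are smooth $G_f$-modules, and $C^i$ is the smooth dual of $P_i$. For $k>2r$, Theorem~\ref{thm:fj} implies
\begin{equation}\label{eq:Pexact}
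H_i(P_\bullet(\Gamma'))=0\quad\text{and}\quad H_i(P_\bullet)=0\qquad(i<r).
\end{equation}
Theorem~\ref{thm:fjintro} follows by duality. As in the introduction we put $M^!_r=H_r(P_\bullet)$.

\section{Special cycles and principal parts}\label{sect:cycles}

From now on $k=1+n/2$. When $\Gamma$ is omitted from the notation, we mean the direct limit over all $\Gamma$ under pullback. Let $\calH$ be the closure of $\SO(V)(\Q)^+$ in $\SO(V)(\A_f)$. It acts smoothly on $H^*(X)$ and $H^*(\hat X)$. By strong approximation, it consists of the elements whose spinor norm is represented by a positive rational number. In particular it contains $\Orth(V_p)'$ for every $p$.

\subsection{The Kudla--Millson lift}
For a positive definite form $T$ of rank $j$, let $\Omega_T$ be the variety of those $x\in V^j$ with $Q(x)=T$. For $x\in\Omega_T(\Q)$, let $\hat X_x$ be the quotient of $\hat\D\cap x^\perp$ by the stabilizer $\Gamma_x$. For $\varphi\in\omega_{V,j}$ and sufficiently small $\Gamma$ we put
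\[
Z(T,\varphi)=\sum_{x\in\Gamma\bs\Omega_T(\Q)}\varphi(x)[\hat X_x]\in H^{2j}(\hat X).
\]

\begin{proposition}\label{prop:km}
Assume that $n>4j$. The map which takes $\alpha$ to
\[
\varphi\longmapsto\sum_{T>0}\alpha(Z(T,\varphi))\,q^T
\]
is an isomorphism $H^{2j}(\hat X)^*\to\Hom_{\Mp_{2j}(\A_f)}(\omega_{V,j},\Cusp_{j,k})$.
\end{proposition}

\begin{proof}
The case $j=0$ is trivial, so let $j>0$.

1. Let $\theta(\tau,\varphi)$ be the theta form of Kudla and Millson \cite{KM}, \cite{Ku1}. Its class in $H^{2j}(X)$ is a holomorphic modular form of weight $k$, equivariant in $\varphi$. The coefficient of index $T\geq0$ is $(-\lambda)^{j-\operatorname{rank}T}$ times a weighted special cycle. By \cite{BLMM}, the coefficients span $H^{2j}(X)$, and the singular ones span $\lambda H^{2j-2}(X)$. In view of \eqref{eq:cone}, the map of the proposition is well defined and injective.

2. Write $\Cusp_{j,k}=\bigoplus_\pi\pi\otimes M_\pi$ with $\pi$ irreducible and $M_\pi$ finite dimensional. Our map is the transpose of an $\calH$-equivariant map
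\[
\bigoplus_\pi\Theta(\pi)\otimes M_\pi^*\longrightarrow H^{2j}(\hat X),
\]
where $\Theta(\pi)$ is the restricted tensor product of the $\Theta(\pi_p)$. We have to show that the kernel vanishes. By Proposition~\ref{prop:local}(ii), it has the form $\bigoplus\Theta(\pi)\otimes N_\pi$ with $N_\pi\subset M_\pi^*$. Suppose that some $\alpha$ gives a non-zero map into $\pi\otimes\mu$, where $\mu\in M_\pi$. Then $N_\pi$ annihilates $\mu$. So it suffices to find, for each irreducible subspace $\pi\subset\Cusp_{j,k}$, an $\alpha$ which gives a non-zero map into $\pi$.

3. Let $f\in\pi$ and $\varphi_0\in\omega_{V,j}$, and let $\xi_0$ be the Petersson product of $\theta(\cdot,\varphi_0)$ with $f$. By Weil's convergence criterion, $\theta$ and $\xi_0$ are square integrable. Representing $\lambda$ by the invariant K\"ahler form, we obtain a functional
\[
\alpha(\xi)=\vol(X_\Gamma)^{-1}\int_{X_\Gamma}\xi\wedge\bar\xi_0\wedge\lambda^{n-2j}
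\]
on $L^2$-cohomology, that is, on $H^{2j}(X)$.

The product $\theta(\tau,\varphi)\wedge\overline{\theta(\tau',\varphi_0)}$ is the value of a theta form of genus $2j$ at $\operatorname{diag}(\tau,-\bar\tau')$. By the Siegel--Weil formula, its normalized integral against $\lambda^{n-2j}$ is a non-zero multiple of the holomorphic Siegel Eisenstein series of weight $k$ attached to $\varphi\otimes\bar\varphi_0$, see \cite{Ku1}, \cite[Section 4]{Ku2}. This holds on each connected component, because by Lemma~\ref{lem:chi} the theta integrals against non-trivial characters vanish. The Eisenstein series converges absolutely, since $k>2j+1$. Unfolding it as in the doubling method \cite{GPR}, and using the reproducing formula at the real place, we find
\[
\alpha(\theta(\cdot,\varphi))=c\int_{\Sp_{2j}(\A_f)}(\varphi,\omega(g)\varphi_0)\,gf\,dg,\qquad c\neq0.
\]
The right hand side lies in $\pi$. In the stable range it does not vanish identically in $f$, $\varphi$ and $\varphi_0$, by the theorem of Li \cite{Li1}, \cite{Li2}. As it is a cusp form, $\alpha$ annihilates the singular coefficients of $\theta$. Hence $\alpha$ factors through $H^{2j}(\hat X)$.
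\end{proof}

\subsection{The complex of special cycles}
Fix $r$ with $n>4r$, and write $\omega=\omega_{V,r}$. Consider sets of $i$ lines in $V$ whose span $E$ is positive definite. Since $\Gamma$ is neat, the stabilizer $\Gamma_E$ of $E$ fixes $E$ pointwise. Put $\hat X_E=\Gamma_E\bs(\hat\D\cap E^\perp)$ and
\[
K_i(\Gamma)=\bigoplus_{\{L_1,\dots,L_i\}\bmod\Gamma}H^{2(r-\dim E)}(\hat X_E)\otimes L_1\wedge\dots\wedge L_i.
\]
The alternating sum of the Gysin maps, obtained by omitting one line, makes this a complex. Let $K_\bullet$ be the direct limit over $\Gamma$.

\begin{proposition}\label{prop:compare}
We have $K_\bullet\cong(\omega\otimes P_\bullet)_{G_f}$, and $H_t(G_f,\omega\otimes P_i)=0$ for all $t>0$ and all $i$.
\end{proposition}

\begin{proof}
1. For a tuple $\sigma=(\ell_1,\dots,\ell_i)$ of lines in $I_0$ with span $I$, and a positive definite form $T$ on $I_0$, we put
\begin{equation}\label{eq:Zsigma}
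Z_\sigma(T,\varphi)=\sum_{x\in\Gamma\bs\Omega_T(\Q)}\varphi(x)\,[\hat X_x]\otimes x\ell_1\wedge\dots\wedge x\ell_i\in K_i.
\end{equation}
Here the class $[\hat X_x]$ is taken in the cohomology of $\hat X_{x(I)}$. For $\alpha\in K_i^*$ we consider the formal series
\[
\theta_\sigma(\alpha,\varphi)=\sum_{T>0}\alpha(Z_\sigma(T,\varphi))\,q^T.
\]
They are equivariant for the stabilizer of $I_0$ in $G_\Q$. We show that they are the Fourier expansions of a unique element of $\Hom_{G_f}(\omega,C^i)$, and that this defines an isomorphism
\begin{equation}\label{eq:iso}
K_i^*\cong\Hom_{G_f}(\omega,C^i).
\end{equation}
It is enough to do this with ordered tuples on both sides and to take alternating parts afterwards.

2. A \emph{type} is an isomorphism class of positive definite rational quadratic spaces with $i$ ordered spanning lines. Both sides of \eqref{eq:iso} are products over the types of dimension $a\leq r$. Fix a type, and realize it by a tuple $\sigma$ spanning $I=\Q e_1+\dots+\Q e_a$ and a form $S$. Its automorphism group $A$ is finite. Put $j=r-a$.

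By Witt's theorem, $G_\Q$ is transitive on the pairs of this type, and the stabilizer of $(\sigma,S)$ is an extension of $A$ by $G_\Q\cap G_I$. By Frobenius reciprocity and Shapiro's lemma, the type contributes
\[
\Ext^t_{G_{I,f}}(\omega,J_{I,S})^A
\]
to $\Ext^t_{G_f}(\omega,C^i)$. Its contribution to $K_i^*$ is $(K_S^*)^A$, where
\[
K_S=\varinjlim_\Gamma\bigoplus_{x\in\Gamma\bs\Omega_S(\Q)}H^{2j}(\hat X_x).
\]

3. By the Hasse--Minkowski theorem there is an $x_0\in\Omega_S(\Q)$. The space $V'=x_0^\perp$ has signature $(n-a,2)$, and $n-a>4j$. We mark the objects attached to $V'$ by a prime. The groups $\SO(V)(\Q)^+$ and $\calH$ are transitive on $\Omega_S(\Q)$ and $\Omega_S(\A_f)$, respectively, and the stabilizer of $x_0$ in $\calH$ is $\calH'$. So $K_S$ is the compact induction of $H^{2j}(\hat X')$ from $\calH'$ to $\calH$. As $\calH$ is locally profinite, the orbit map has a continuous section $s:\Omega_S(\A_f)\to\calH$. It identifies
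\begin{equation}\label{eq:triv1}
K_S\cong\calS(\Omega_S(\A_f))\otimes H^{2j}(\hat X').
\end{equation}

The largest quotient of $\omega$ on which the center of the Heisenberg group acts as on $J_{I,S}$ is $\calS(\Omega_S(\A_f)\times V(\A_f)^j)$. The group $G_{I,f}$ acts on it fiberwise over $\Omega_S(\A_f)$. Replacing $\varphi(x,y)$ by $\varphi(x,s(x)y)$ and using $V=x_0(I)\oplus V'$, we identify this quotient with
\begin{equation}\label{eq:triv2}
\calS(\Omega_S(\A_f))\otimes\omega_S\otimes\omega_{V',j},
\end{equation}
where $G_{I,f}$ acts trivially on the first factor. Taking coinvariants for the Heisenberg group is exact. So \eqref{eq:thetadec} and the Stone--von Neumann theorem give
\begin{equation}\label{eq:ext}
\Ext^t_{G_{I,f}}(\omega,J_{I,S})\cong\Hom_\C\big(\calS(\Omega_S(\A_f)),\,\Ext^t_{\Mp_{2j}(\A_f)}(\omega_{V',j},\Cusp_{j,k-a/2})\big).
\end{equation}

4. Let $t>0$. The inner group in \eqref{eq:ext} is dual to a direct sum of groups $H_t(\Sp_{2j}(\A_f),\omega_{V',j}\otimes\pi^\vee)$ with $\pi$ irreducible and unitary. Now $\Sp_{2j}(\A_f)$ is the increasing union of products of finitely many local groups with a compact group. So these homology groups vanish by Proposition~\ref{prop:local}(i) and the K\"unneth formula. Since $\Ext^t_{G_f}(\omega,C^i)$ is the dual of $H_t(G_f,\omega\otimes P_i)$, the second assertion follows.

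5. Let $t=0$, and suppose that $\varphi$ has the image $\varphi_0\otimes\varphi_1\otimes\varphi'$ in \eqref{eq:triv2}. The cycle attached to $(x_0,y)$ depends only on the projection of $y$ to $V'^j$. Hence, in terms of \eqref{eq:triv1}, the part of index $S$ of $\theta_\sigma(\alpha,\varphi)$ is the product of the Jacobi theta function of $\varphi_1$ with
\[
\sum_{T'>0}\alpha\big(\varphi_0\otimes Z'(T',\varphi')\big)\,q^{T'}.
\]
By Proposition~\ref{prop:km} for $V'$ and by \eqref{eq:ext}, this defines an isomorphism from $K_S^*$ onto $\Hom_{G_{I,f}}(\omega,J_{I,S})$. The equivariance noted in Step 1 shows that it commutes with $A$. It also shows that the resulting homomorphism $\omega\to C^i$ has the prescribed expansion at every tuple in $I_0$. This proves \eqref{eq:iso}.

Finally, \eqref{eq:Zsigma} gives $\partial Z_\sigma(T,\varphi)=Z_{\partial\sigma}(T,\varphi)$, and every tuple of pairwise orthogonal lines is $G_\Q$-conjugate to one in $I_0$. So \eqref{eq:iso} respects the differentials. It is the transpose of the map $(\omega\otimes P_i)_{G_f}\to K_i$ that takes $\varphi\otimes[\sigma,T]$ to $Z_\sigma(T,\varphi)$, where $[\sigma,T]$ denotes the $T$-th Fourier coefficient at $\sigma$, at any level fixing $\varphi$. This map is therefore an isomorphism of complexes.
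\end{proof}

\section{The complement of the special divisors}\label{sect:main}

We use the weight spectral sequence of an arrangement, in its Mayer--Vietoris form; compare \cite{De}, \cite{Du}.

\begin{lemma}\label{lem:weight}
Let $w<n/2$. If $w$ is odd, then $\Gr^W_wH^d(\hat U)=0$. If $w=2r$, then
\[
\Gr^W_{2r}H^d(\hat U)\cong H_{2r-d}(K_\bullet).
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be a finite union of $\Gamma$-orbits of positive lines, and let $\iota:\hat U_\Sigma\to\hat X_\Gamma$ be the complement of the corresponding divisors. The hyperplanes $L^\perp$ with $L\in\Sigma$ are locally finite in $\hat\D$, and finitely many of them meet exactly when the lines span a positive definite space. Hence $\iota_!\C$ has a resolution whose $i$-th term is the sum of the direct images of the constant sheaves on the $\hat X_E$, over the $\Gamma$-orbits of $i$-element subsets of $\Sigma$ with positive definite span $E$. Indeed, the stalk of this complex at a point of the divisor is the augmented cochain complex of a simplex.

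Cohomology with compact supports and Poincar\'e duality give a spectral sequence of mixed Hodge structures
\[
E_1^{-i,t}=\bigoplus H^{t-2\dim E}(\hat X_E)(-\dim E)\;\Longrightarrow\;H^{t-i}(\hat U_\Sigma),
\]
in which $d_1$ is the alternating sum of the Gysin maps. The term $E_1^{-i,t}$ has weights at least $t$. If $t\leq w$, then $t-2\dim E<(n-\dim E)/2$. So by \eqref{eq:cone} the term is pure of weight $t$, and it vanishes for odd $t$. Therefore only the row $t=w$ remains after applying the exact functor $\Gr^W_w$. The lemma follows on passing to the limit over $\Sigma$ and $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:pure} and \ref{thm:lift}]
The case $w=0$ is trivial, and odd $w$ are covered by Lemma~\ref{lem:weight}. Let $w=2r$ with $0<4r<n$. Then $k>2r$. By Proposition~\ref{prop:compare}, the complex $K_\bullet$ computes the hyperhomology of $G_f$ with coefficients in $\omega\otimes P_\bullet$. So there is a spectral sequence
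\[
H_t\big(G_f,\omega\otimes H_i(P_\bullet)\big)\;\Longrightarrow\;H_{t+i}(K_\bullet).
\]
From \eqref{eq:Pexact} we obtain
\[
H_i(K_\bullet)=0\quad(i<r),\qquad H_r(K_\bullet)\cong(\omega\otimes M^!_r)_{G_f}.
\]
By Lemma~\ref{lem:weight}, it follows that $\Gr^W_{2r}H^d(\hat U)=0$ for $d>r$. For $d<r$ this holds because the weights of $H^d$ are at most $2d$.

Pullback to finite covers is injective, so the same vanishing holds for $\hat U_\Gamma$. The class $\lambda$ is a combination of special divisors and hence vanishes in $H^2(U_\Gamma)$. By the Gysin sequence, $H^d(U_\Gamma)$ injects into $H^d(\hat U_\Gamma)$, which gives the vanishing for $U_\Gamma$.

If $d<n/4$, all weights of $H^d$ are less than $n/2$, so $H^d$ is pure of weight $2d$. Since its Hodge types $(p,q)$ satisfy $p,q\leq d$, it is of type $(d,d)$ and equal to $F^d$. This proves Theorem~\ref{thm:pure}. The isomorphism of Theorem~\ref{thm:lift} is the composite
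\[
(\omega\otimes M^!_r)_{G_f}\cong H_r(K_\bullet)\cong\Gr^W_{2r}H^r(\hat U)=H^r(\hat U)\cong\varinjlim_\Gamma\Omega^r_{\log}(\hat X_\Gamma).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:explicit}
Let $f\in M^!_r$ be represented by the principal part $\sum c(\gamma,\sigma,T)\,\gamma[\sigma,T]$, with $\gamma\in\Mp_{2r}(\Z)$ and $\sigma$ in $I_0$, at a level which fixes $\varphi$. Then $\Phi_r(\varphi\otimes f)$ is the unique logarithmic form whose $r$-fold residues are given by the cycle
\[
\sum c(\gamma,\sigma,T)\,Z_\sigma(T,\omega(\gamma)^{-1}\varphi)\in K_r.
\]
For $r=1$ we have $P_2=0$, so $M^!_1$ consists of the principal parts which annihilate all cusp forms. By \cite[Theorem 3.1]{Bo2}, these are the principal parts of the weakly holomorphic forms of weight $2-k$. The displayed cycle is then, up to a constant factor, the divisor of the corresponding Borcherds product.
\end{remark}

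\section{Applications}\label{sect:appl}

\subsection{Higher relations among special cycles}

\begin{proof}[Proof of Theorem \ref{thm:gersten}]
Each $Y\in X^{(c)}$ is a modular variety of dimension $n-c$ for a neat congruence subgroup. Its special divisors map onto the special subvarieties of codimension $c+1$ contained in its image. Singular loci and intersections of special subvarieties are again unions of special subvarieties. So we may filter the cohomology of $X_\Gamma$ by supports in finite unions of special subvarieties, as in \cite{BO}. This gives a spectral sequence
\[
E_1^{c,q}=\bigoplus_{Y\in X^{(c)}}H^{q-c}(U_Y)(-c)\;\Longrightarrow\;H^{c+q}(X_\Gamma),
\]
compatible with weights, in which $d_1$ is the residue map.

We apply $\Gr^W_{2r}$. Only terms with $c\leq r$ contribute, and for these we have $2(r-c)<(n-c)/2$. By Theorem~\ref{thm:pure} for $Y$, which is trivial when $c=r$, only the row $q=r$ remains, and its terms are $\bigoplus_Y\Omega^{r-c}_{\log}(Y)$. The cohomology of this row in degree $c$ is therefore $\Gr^W_{2r}H^{c+r}(X_\Gamma)$. Since $c+r\leq2r<n/2$, the group $H^{c+r}(X_\Gamma)$ is pure of weight $c+r$. So the cohomology vanishes for $c<r$, and it equals $H^{2r}(X_\Gamma,\C)$ for $c=r$.
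\end{proof}

\subsection{K3 surfaces of Picard number one}
By taking invariants under a finite group, Theorem~\ref{thm:pure} extends to all congruence subgroups of $\Orth(V)(\Q)$ that preserve $\D$. Logarithmic forms are then understood as invariant forms on a neat cover. The moduli space $\mathcal F_{2e}$ of quasi-polarized K3 surfaces of degree $2e$ is such a quotient with $n=19$, and its special divisors are the Noether--Lefschetz divisors.

\begin{corollary}
Let $d\leq4$, and let $Z\subset\mathcal F_{2e}$ be a finite union of Noether--Lefschetz divisors. After removing finitely many further Noether--Lefschetz divisors, every class in $H^d(\mathcal F_{2e}\setminus Z,\C)$ is represented by a unique logarithmic $d$-form. For $d\geq1$, this form is a Borcherds lift of genus $d$ with $k=21/2$.
\end{corollary}

\begin{proof}
We have $19>4d$, so Theorems~\ref{thm:pure} and~\ref{thm:lift} apply.
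\end{proof}

\end{document}
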